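\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bF}{\mathbf F}
\newcommand{\rH}{\mathrm H}
\newcommand{\rT}{\mathrm T}
\newcommand{\Dqc}{\mathrm D_{\mathrm{qc}}}
\newcommand{\dR}{\mathrm{dR}}
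\newcommand{\cris}{\mathrm{cris}}
\newcommand{\wt}{\widetilde}
\newcommand{\sv}{\mathsf v}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Derived invariance of liftability over artin rings]{Noncommutative Lifts and Derived Invariance of Liftability over Artin Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a perfect field of characteristic $p\geq 7$. We prove that for every $n$, liftability of smooth proper varieties to $W_n(k)$ is a derived invariant, with no assumption on dimension or cohomology. In contrast, for every prime $p$ and every artin local ring $(A,\fm)$ with perfect residue field and $0\neq p\in\fm^2$, we construct derived equivalent varieties of which exactly one lifts to $A$. For $p\geq7$, our results settle Lieblich's question over all truncations of regular local rings and over all rings with $\fm^3=0$. We also give a criterion over more general rings, which applies when $\rH^2(Y,\cO_Y)=0$.
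\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Let $k$ be a perfect field of characteristic $p>0$, let $W=W(k)$, and let $(A,\fm)$ be an artin local ring with residue field $k$. A lift of a smooth proper variety $X$ to $A$ gives a lift of its derived category. For a Fourier--Mukai partner $Y$ of $X$, this is only a noncommutative deformation of $Y$. The directions in which such deformations move are
\[
\rH^0(Y,\textstyle\bigwedge^2\rT_Y)\oplus\rH^1(Y,\rT_Y)\oplus\rH^2(Y,\cO_Y),
\]
and only the middle summand deforms the scheme $Y$. We say that \textbf{liftability to $A$ is a derived invariant} if every smooth proper Fourier--Mukai partner of a variety that lifts to $A$ also lifts to $A$. The infinitesimal part of a question of Lieblich can then be put as follows.

\begin{question}[{see \cite[Question 2.7]{AB}}]\label{question}
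For which $A$ is liftability to $A$ a derived invariant?
\end{question}

Moore \cite[Theorem B]{Moore} proved invariance when $\fm^2=0$ and $p\neq2$, which includes $A=W_2(k)$. This was found independently by Kurama and Perry (see \cite[\S1.2]{Moore}). For larger rings, the known results restrict the varieties. The strongest is due to Kurama \cite[Theorem 1.2]{Kurama}, extending \cite[Corollary 1.4]{Moore}: if $X$ lifts to $A$ and $\rH^0(Y,\bigwedge^2\rT_Y)=0$, then $Y$ lifts to $A$. That hypothesis removes the noncommutative directions altogether. Our main theorem allows them.

\begin{theorem}[Theorem \ref{theorem-main}]\label{intro-main}
Let $p\geq7$. Let $X,Y$ be smooth proper $k$-varieties that are derived equivalent, or more generally admit a fully faithful Fourier--Mukai functor $\Dqc(Y)\to\Dqc(X)$. If $X$ lifts to $A$, then $Y$ lifts to $A$ in each of the following cases.
\begin{enumerate}
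\item $A=W_n(k)$, for any $n$.
\item $\fm^3=0$ and $p\notin\fm^2$.
\item $\rH^2_{\cris}(Y/W)\to\rH^2(Y,\cO_Y)$ is surjective, and one of the following holds: $A$ is a quotient of a complete discrete valuation ring of absolute ramification index $e<p/6$, or $\fm^r=0$ for some $r<p/2$.
\end{enumerate}
\end{theorem}

Cases (1) and (2) put no condition on $X$ or $Y$. Over a ramified ring, some condition is always needed.

\begin{theorem}[Theorem \ref{theorem-ramified}]\label{intro-ramified}
Let $p$ be any prime, and assume $0\neq p\in\fm^2$. Then there are derived equivalent smooth projective $k$-varieties $X,Y$ such that $X$ lifts to $A$ and $Y$ does not.
\end{theorem}

Together these answer Question \ref{question} for two classes of rings. The first contains every artinian quotient of a discrete valuation ring with residue field $k$.

\begin{corollary}[Corollary \ref{corollary-classification}]
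Let $p\geq7$. Assume that $A$ is the quotient of a regular local ring by a power of its maximal ideal, or that $\fm^3=0$. Then liftability to $A$ is a derived invariant if and only if $pA=0$ or $p\notin\fm^2$.
\end{corollary}

\begin{remark}
Our estimates do not reach $p\leq5$, and we do not determine the answer for all rings with $p\notin\fm^2$ and $\fm^3\neq0$. Kurama's theorem holds for every $p$ and $A$, so it also covers cases outside Theorem \ref{intro-main}.
\end{remark}

\subsection{Highlights of other key results}

\subsubsection{Noncommutative lifts}
A lift of $X$ produces a lift of $\cO_Y$ as an algebroid (Proposition \ref{proposition-algebroid}). Algebroid deformations were introduced by Kontsevich \cite{KoAlg} and related to deformations of categories by Lowen \cite{Lowen}. The main theorem thus reduces to a statement about $Y$ alone.

\begin{theorem}[Theorem \ref{theorem-nc-to-commutative}]
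In each case of Theorem \ref{intro-main}, if $Y$ has a noncommutative lift to $A$, then $Y$ lifts to $A$ as a scheme.
\end{theorem}

We show, one order at a time, that the noncommutative lift is the quantization of a commutative lift equipped with a Poisson structure and a de Rham $2$-cocycle. In characteristic $0$, the related description by twisted Poisson structures is due to Kontsevich \cite{KoAlg} and Yekutieli \cite{Yek}. The induction needs to extend classes in $\rH^2(\cO)$ to de Rham classes. Over the Witt vectors, the lift constructed so far gives just enough Hodge--de Rham degeneration to construct the next one.

\subsubsection{Formality with $p$-adic weights}
To quantize over $W_n(k)$ for all $n$, we need a formality morphism whose denominators grow slowly. Banks, Panzer and Pym \cite{BPP} expressed the weights of the logarithmic formality morphism \cite{ARTW} as integer combinations of normalized multiple zeta values. These are complex numbers, so we construct a $p$-adic counterpart (Theorem \ref{theorem-weights}). We use the same moduli spaces as \cite{BPP}, but replace integration by projection to an eigenspace of a Galois automorphism. Deducing formality from an automorphism with distinct weights is an idea used by Petersen \cite{Petersen}, and denominators of the same size occur for associators in \cite{APS}.

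\subsection{Conventions}
\begin{enumerate}
\item Lifts are flat. Derived equivalences are $k$-linear Fourier--Mukai equivalences.
\item We write $A_n=A/\fm^n$, $\fm_n=\fm/\fm^n$ and $I_n=\fm^n/\fm^{n+1}$. Note that $\fm_{n+1}$ is an $A_n$-module.
\item $v$ is the $p$-adic valuation with $v(p)=1$, and $u=1/(p-1)$. We use $v(q!)\leq(q-1)u$ for $q\geq1$.
\item For $N\geq0$ we put $\ell(N)=\lfloor Nu\rfloor+v(\lfloor Nu\rfloor!)$. If $p$ is odd and $\lambda$ topologically generates $\bZ_p^\times$, then $\ell(N)=\sum_{i=1}^Nv(\lambda^i-1)$.
\item Koszul signs whose values play no role are written $\pm$.
\end{enumerate}

\part{Quantization in mixed characteristic}

\section{Formality with $p$-adic weights}

\subsection{Graphs and weights}
We recall the formalism of \cite[\S\S5--6]{Ko}, with signs as in \cite{AMM}. Let $N=2n+m-2\geq0$. Let $C=\overline C_{n,m}$ be Kontsevich's compactified space of configurations of $n$ points $z_a$ in the upper half plane and $m$ real points $x_1<\dots<x_m$. It is an oriented $N$-manifold with corners.

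A \textbf{graph} $\Gamma$ has $n$ aerial vertices, $m$ terrestrial vertices, and an ordered set of edges. Edges start at aerial vertices and are not loops. A graph defines an operator $\cU_\Gamma$ which takes $n$ polyvector fields on a formal affine space to an $m$-differential operator. It has integer coefficients, is $\GL$-equivariant, and takes one partial derivative for each edge.

Suppose we are given weights $c_\Gamma$ for the graphs with $N$ edges. We require them to be alternating in the edges, invariant under relabeling the aerial vertices, and equal to $1$ when $N=0$. Put $\cU_n=\sum c_\Gamma\cU_\Gamma$, where graphs are taken up to the order of edges. By \cite[\S6.4]{Ko}, $\cU$ is an $L_\infty$-morphism provided that, for every $\Gamma$ with $N-1$ edges,
\begin{equation}\label{equation-stokes}
\sum_\epsilon\pm c_{\Gamma/\epsilon}+\sum\pm c_{\Gamma'}c_{\Gamma''}=0.
\end{equation}
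The first sum runs over the faces $S^1\times\overline C_{n-1,m}$ where two aerial vertices joined by exactly one edge $\epsilon$ collide. The second runs over the faces $\overline C_{n',m'}\times\overline C_{n-n',m-m'+1}$ where a set of vertices that no edge leaves collapses to a real point. Here $\Gamma'$ is the subgraph on that set and $\Gamma''$ is the quotient. The signs come from the boundary orientation and from reordering edges.

\begin{theorem}\label{theorem-weights}
Let $p$ be odd. There are weights $c_\Gamma\in\bQ_p$ satisfying \eqref{equation-stokes} and the following.
\begin{enumerate}
\item $v(c_\Gamma)\geq-\ell(N-1)$ if $\Gamma$ has $N\geq1$ edges.
\item $\cU_1$ is the Hochschild--Kostant--Rosenberg (HKR) map.
\item For $n\geq2$, $\cU_n$ vanishes if all its arguments are vector fields. It also vanishes if one argument is a constant function or an affine vector field.
\end{enumerate}
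\end{theorem}

\subsection{Construction of the weights}
Let $M$ be the moduli space over $\bQ$ of genus $0$ curves with the $2n+m+1$ marked points $z_a,w_a,x_b,\infty$. Let $\overline M$ be its Deligne--Mumford compactification. The boundary divisors $D_T$ are indexed by the proper subsets $T\subset\{z_a,w_a,x_b\}$ with $|T|\geq2$. Two of them meet exactly when the subsets are nested or disjoint.

Let $\wt M$ be the real oriented blow-up of $\overline M(\mathbf C)$ along the boundary. It is homotopy equivalent to $M(\mathbf C)$. For a closed union of strata $Z$, we write $\wt Z\subset\wt M$ for its preimage. Setting $w_a=\bar z_a$ defines a continuous map $C\to\wt M$.

A \textbf{cluster} $S$ and its stratum $Z_S$ are of one of two types.
\begin{itemize}
\item Type I: $S$ is a set of at least two aerial vertices, and $Z_S=D_{\{z_a\}_{a\in S}}\cap D_{\{w_a\}_{a\in S}}$.
\item Type II: $S$ is a set of vertices such that the set $T$ of all $z_a,w_a,x_b$ with $a,b\in S$ indexes a divisor, and $Z_S=D_T$.
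\end{itemize}
Each codimension one face of $C$ belongs to a cluster $S$ and maps to $\wt Z_S$. With $B=\bigcup_S\wt Z_S$, we get a class $[C]\in\rH_N(\wt M,B;\bZ_p)$.

Let $j:M\to\overline M$ be the inclusion. For closed unions of strata $Z'\subset Z$, proper base change and Artin's comparison theorem identify $\rH^*(\wt Z,\wt Z';\bZ_p)$ with the \'etale cohomology $\rH^*_c((Z\setminus Z')_{\overline\bQ},\mathrm Rj_*\bZ_p)$. So $\mathrm{Gal}(\overline\bQ/\bQ)$ acts on these groups. The action is compatible with exact sequences, Mayer--Vietoris spectral sequences, cup products, and the projections of strata to their factors.

Fix a topological generator $\lambda$ of $\bZ_p^\times$ and a Galois element $\gamma$ acting on $\rH^1(\mathbf G_m,\bZ_p)$ by $\lambda$. On homology, which is computed by the dual complexes, we let $\gamma$ act by the transpose.

\begin{lemma}\label{lemma-purity}
For every closed stratum $Z$, including $\overline M$, the element $\gamma$ acts on $\rH^i(\wt Z;\bZ_p)$ and $\rH_i(\wt Z;\bZ_p)$ by $\lambda^i$.
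\end{lemma}
\begin{proof}
The open stratum is a product of hyperplane arrangement complements, and $\wt Z$ is homotopy equivalent to a trivial torus bundle over it. So its cohomology is torsion free and generated in degree $1$. The degree $1$ part is spanned by classes of cross-ratios, which are units on $M$ defined over $\bQ$.
\end{proof}

Nonempty intersections of the $Z_S$ are closed strata. The Mayer--Vietoris spectral sequence therefore gives:
\begin{itemize}
\item[$(*)$] The eigenvalues of $\gamma$ on $\rH^i(B;\bQ_p)$ lie in $\{1,\lambda,\dots,\lambda^i\}$. A $\lambda^i$-eigenvector that vanishes on every $\wt Z_S$ is zero.
\end{itemize}

For an edge $\epsilon$ from $a$ to $b$, let $\omega_\epsilon\in\rH^1(\wt M;\bZ)$ be the class of the unit
\[
f_\epsilon=(z_b-z_a)/(z_b-w_a),
\]
where $z_b$ means $x_b$ if $b$ is terrestrial. Put $\omega_\Gamma=\prod_\epsilon\omega_\epsilon$.

\begin{lemma}\label{lemma-restriction}
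If $\Gamma$ has $N$ edges, then $\omega_\Gamma$ vanishes on every $\wt Z_S$. If $\Gamma$ has $N-1$ edges, then $\omega_\Gamma|_{\wt Z_S}$ is zero except in the following cases.
\begin{enumerate}
\item $S$ is of type I and consists of two vertices joined by exactly one edge $\epsilon$. The restriction is $\pm\omega_\epsilon\cup\omega_{\Gamma/\epsilon}$.
\item $S$ is of type II and no edge leaves $S$. The restriction is $\pm\omega_{\Gamma'}\times\omega_{\Gamma''}$, and it is zero unless both factors have top degree.
\end{enumerate}
\end{lemma}
\begin{proof}
All the open moduli spaces are affine, so they have no cohomology above their dimension.

In type II we have $Z_S=\overline M{}'\times\overline M{}''$, of dimension $N-1$. If $\epsilon$ leaves $S$, then $f_\epsilon$ restricts to $1$. Otherwise it restricts to the corresponding unit on $M'$ or $M''$. The claims follow.

In type I with $|S|=s$, we have $Z_S=\overline{\mathfrak M}_{0,s+1}\times\overline{\mathfrak M}_{0,s+1}\times\overline M{}''$ and $\dim M''=N-2s+2$. Edges not contained in $S$ give classes pulled back from $M''$. For two edges contained in $S$, the ratio $f_\epsilon/f_{\epsilon'}$ restricts to a unit on the first factor, which has dimension $s-2$. So a product of more than $s-1$ such classes vanishes. Hence $\omega_\Gamma$ restricts to zero if $\Gamma$ has more than $N-s+1$ edges. With $N-1$ edges, only case (1) remains.
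\end{proof}

Let $\Gamma$ have $N$ edges. By Lemma \ref{lemma-restriction} and $(*)$, $\omega_\Gamma$ vanishes in $\rH^N(B;\bQ_p)$. Since $\lambda^N$ is not an eigenvalue on $\rH^{N-1}(B;\bQ_p)$, there is a unique lift $\wt\omega_\Gamma\in\rH^N(\wt M,B;\bQ_p)$ with $\gamma\wt\omega_\Gamma=\lambda^N\wt\omega_\Gamma$. We define
\[
c_\Gamma=\langle\wt\omega_\Gamma,[C]\rangle.
\]
This is alternating in the edges. Relabeling aerial vertices is an automorphism over $\bQ$ that preserves $B$ and $[C]$, so it preserves the weights.

\subsection{Proof of Theorem \ref{theorem-weights}}

\subsubsection*{The relations}
Let $\Gamma$ have $N-1$ edges. For a cluster $S$, let $B_S$ be the intersection of $\wt Z_S$ with the union of the other $\wt Z_{S'}$. In the two cases of Lemma \ref{lemma-restriction}, a cluster $S'\neq S$ with $Z_{S'}\cap Z_S\neq\emptyset$ induces a cluster for $M'$ or for $M''$. Hence $\pm\omega_\epsilon\cup\wt\omega_{\Gamma/\epsilon}$, respectively $\pm\wt\omega_{\Gamma'}\times\wt\omega_{\Gamma''}$, defines a class $\eta_S\in\rH^{N-1}(\wt Z_S,B_S;\bQ_p)$. Put $\eta_S=0$ for the other clusters.

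Extend each $\eta_S$ by zero to $B$. The class $\omega_\Gamma|_B-\sum\eta_S$ is a $\lambda^{N-1}$-eigenvector that vanishes on every $\wt Z_S$, so it is zero by $(*)$. Since $\partial[C]$ is a boundary in $\wt M$, we get $\sum_S\langle\eta_S,\partial[C]\rangle=0$. In case (1), $\omega_\epsilon$ has degree one on the circle factor of the face. So this identity is \eqref{equation-stokes}.

\subsubsection*{Part (1)}
The Mayer--Vietoris spectral sequence filters $\rH_{N-1}(B;\bZ_p)$ by subquotients of
\[
\bigoplus_{|\cS|=N-i}\rH_i\Bigl(\bigcap_{S\in\cS}\wt Z_S;\bZ_p\Bigr),\qquad 0\leq i\leq N-1,
\]
where $\cS$ runs over sets of clusters. The top quotient is the one with $i=0$. The component of $\partial[C]$ at $\cS$ in this quotient is the signed number of zero-dimensional corners of $C$ whose set of clusters is $\cS$.

We claim that this number is zero. If the intersection is nonempty and $|\cS|=N$, all the clusters have type II for dimension reasons, and they form a binary tree on the points $z_a,w_a,x_b$. Each of their subsets contains both or neither of $z_1,w_1$, so $\{z_1,w_1\}$ is one of them. Removing this cluster from $\cS$ leaves a union of edges of $C$, each a copy of the interval $\overline C_{1,1}$. Both ends of such an interval have cluster set $\cS$, and they cancel. This proves the claim.

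Let $P(t)=\prod_{i=1}^{N-1}(t-\lambda^i)$. By the claim and Lemma \ref{lemma-purity}, $P(\gamma)\partial[C]=0$. So $P(\gamma)[C]$ is the image of some $y\in\rH_N(\wt M;\bZ_p)$, and
\[
P(\lambda^N)c_\Gamma=\langle\wt\omega_\Gamma,P(\gamma)[C]\rangle=\langle\omega_\Gamma,y\rangle\in\bZ_p.
\]
Finally, $v(P(\lambda^N))=\ell(N-1)$.

\subsubsection*{Part (2)}
On $m$-vector fields, $\cU_1$ is a constant $a_m$ times the HKR map, and $a_0=1$. Both maps respect brackets on cohomology. Bracketing with functions gives $a_{m-1}=a_ma_0$, so $a_m=1$.

\subsubsection*{Part (3)}
If all arguments are vector fields, then $n=2$ and $\Gamma$ is the $2$-cycle. Exchanging its vertices exchanges its edges, so $c_\Gamma=-c_\Gamma=0$. For the rest we use the following observation.
\begin{itemize}
\item[$(**)$] If a proper subset of the aerial vertices has $s\geq 1$ elements and meets fewer than $2s$ edges, then $c_\Gamma=0$.
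\end{itemize}
Indeed, the remaining edges give more than $N-2s$ classes pulled back from a moduli space of dimension $N-2s$, so $\omega_\Gamma=0$.

This leaves graphs $\Gamma$ with a vertex $\sv$ that meets exactly two edges $a\to\sv\to b$. Replace these edges by $a\to\sv\to\sv'\to b$ and apply \eqref{equation-stokes} to the new graph. Contracting $a\to\sv$ or $\sv\to\sv'$ gives $\pm c_\Gamma$. So does contracting $\sv'\to b$ when $b$ is aerial. Contracting any other edge gives zero, by $(**)$ for $\{\sv,\sv'\}$. Now let $S$ be a type II cluster that no edge leaves.
\begin{itemize}
\item If $a\in S$, then $(**)$ applies to $\{\sv,\sv'\}$ in the subgraph.
\item If $\sv'\notin S$, then $(**)$ applies to $\{\sv,\sv'\}$ in the quotient.
\item If $a\notin S$ and $\sv\in S$, then $(**)$ applies to $\{\sv\}$ in the subgraph.
\item If $\sv\notin S$ and $\sv'\in S$, then $(**)$ applies to $\{\sv'\}$ in the subgraph, unless $b$ is terrestrial and $S=\{\sv',b\}$. That case gives $\pm c_\Gamma$ by part (2).
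\end{itemize}
The relation therefore reads $(\pm1\pm1\pm1)c_\Gamma=0$, so $c_\Gamma=0$. \qed

\section{Quantization over artin rings}

\subsection{Statement}
In \S\S3--5 we assume $p\geq7$, and that $A$ is of one of two kinds.
\begin{itemize}
\item[(A)] $A$ is a quotient of a complete discrete valuation ring $V$ of absolute ramification index $e<p/6$.
\item[(B)] $\fm^r=0$ for some $r<p/2$.
\end{itemize}
Let $Y$ be a smooth proper $k$-variety. Fix a finite cover by affine opens $U_i$ with \'etale coordinates $x^{(i)}$, which we call charts. A lift $Y_n$ of $Y$ to $A_n$ always comes with lifts of the charts.

Let $(\check C^\bullet(Y_n),d)$ be the total alternating \v Cech complex of $\Omega^\bullet_{Y_n/A_n}$. For a cochain $\beta$, we write $\beta^0$ for its component with values in $\cO$. The \v Cech differential is $\delta$.

Assume $I_n\neq0$. A \textbf{datum} on $Y_n$ is a pair
\[
\pi\in\Gamma(Y_n,\fm_{n+1}\otimes\textstyle\bigwedge^2\rT),\qquad\beta\in\fm_{n+1}\otimes\check C^2(Y_n).
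\]
The \textbf{reduction} of an object with coefficients in $\fm_{n+1}$ is its image under $\fm_{n+1}\to\fm_n$. It vanishes exactly when the coefficients lie in $I_n$. If $\cO'$ lifts an open part of $\cO_{Y_n}$ to $A_{n+1}$, then $\fm\cO'=\fm_{n+1}\otimes\cO_{Y_n}$ there.

\begin{proposition}\label{proposition-quantization}
To every datum one can attach bidifferential operators $b_{ijl}:\cO_{Y_n}\times\cO_{Y_n}\to\fm_{n+1}\otimes\cO_{Y_n}$ on $U_{ijl}$. The construction is local on $Y$, involves only the indices $i,j,l$, and commutes with reduction. For a local lift $\cO'$ to $A_{n+1}$, put $f*_{ijl}g=fg+b_{ijl}(f,g)$. Then the following hold.
\begin{enumerate}
\item Adding a section $\epsilon$ of $I_n\otimes\bigwedge^2\rT_Y$ to $\pi$ adds $\cU_1(\epsilon)$ to $b_{iii}$.
\item Adding $\eta\in I_n\otimes\check C^2(Y)$ to $\beta$ adds $\pm\eta^0_{ijl}fg$ to $b_{ijl}(f,g)$, with a fixed sign.
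\item If $d\beta$ and $[\pi,\pi]$ reduce to zero, the associator of $*_{iii}$ is $\pm\frac12\cU_1([\pi,\pi])$.
\item If $d\beta$ reduces to zero and $[\pi,\pi]=0$, the associator for the indices $i_0,\dots,i_3$ is $(f,g,h)\mapsto\pm(\delta\beta^0)_{i_0\dots i_3}fgh$.
\end{enumerate}
\end{proposition}

The construction combines the Fedosov resolution, as in \cite[\S7]{Ko} and \cite{Dol}, with divided power forms on simplices in the spirit of \cite{Cartan}.

\subsection{A resolution with a valuation}
Choose a surjection $(\Lambda,\fn)\to(A,\fm)$, with $\Lambda=V$ in case (A) and $\Lambda$ a power series ring over $W$ in case (B). Let $\sigma$ be a set of at most four indices. Lift an affine open of $Y_n$ contained in $U_\sigma$ to an $\fn$-adically complete, formally smooth $\Lambda$-algebra $R$. Lift the charts to $R$, and lift $\pi$ and $\beta$ with coefficients in $\fn R$. Extend $v$ to $R[1/p]$ as the order of divisibility by $p$, or by a uniformizer of $V$, normalized by $v(p)=1$.

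Let $\Omega$ be the tensor product of $\Omega^\bullet_{R/\Lambda}[1/p]$ with the polynomial forms on the simplex $\Delta^\sigma=\{\sum_{j\in\sigma}t_j=1\}$. Put $y^{(i)}=1\otimes x^{(i)}-x^{(i)}\otimes1$. The algebra of jets $R[[y^{(i)}]]$ does not depend on $i$, and neither does
\[
\cF=\Omega[[y^{(i)}]],\qquad D=d_t+\sum_adx_a(\partial_{x_a}-\partial_{y_a}).
\]
Fix $i\in\sigma$, and use the variables $x=x^{(i)}$, $y=y^{(i)}$ and $t=(t_j)_{j\neq i}$. For $c\in R[1/p]$, put
\[
v\Bigl(c\,\frac{y^\alpha}{\alpha!}\,\frac{t^\kappa}{\kappa!}\,dx^J\,dt^L\Bigr)=v(c)+u\bigl(|\alpha|+|J|-|\kappa|-|L|\bigr).
\]
The valuation of a series is the infimum over its terms, possibly $-\infty$. We have $v(fg)\geq v(f)+v(g)$. The valuation does not depend on $i$, because the $y^{(j)}$ are power series in $y$ over $R$ without constant term, and because $v(t_i^q/q!)\geq-qu$. We say that a multilinear operator has valuation $\geq\theta$ if it raises the sum of the valuations of its arguments by at least $\theta$.

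Let $\iota:R[1/p]\to\cF$ be the Taylor expansion $f\mapsto1\otimes f$. Let $\rho_i:\cF\to R[1/p]$ set $y,t,dx,dt$ to zero. Both have valuation $\geq0$.

\begin{lemma}\label{lemma-homotopy}
There is an operator $h_i$ of degree $-1$ and valuation $\geq0$ with $Dh_i+h_iD=1-\iota\rho_i$, $h_i^2=0$ and $\rho_ih_i=0$. It commutes with restriction to the faces of $\Delta^\sigma$ containing $i$, and it does not decrease $|\alpha|+|J|$.
\end{lemma}
\begin{proof}
The differential $d_t-\sum dx_a\partial_{y_a}$ is a tensor product of differentials in one variable. These are contracted by $t^qdt/q!\mapsto t^{q+1}/(q+1)!$ and $y^qdx/q!\mapsto-y^{q+1}/(q+1)!$. Take the tensor product of the contractions, in an order fixed once for all indices. The remaining term $\sum dx_a\partial_{x_a}$ has valuation $\geq0$ and raises $|\alpha|+|J|$, so the homological perturbation lemma applies.
\end{proof}

We now interpolate between the charts. Let $s_j:\Omega^1_{R/\Lambda}\to R[[y]]$ be the $R$-linear map with $s_j(dx_a^{(j)})=y_a^{(j)}$, and put $z_a=\sum_jt_js_j(dx_a)$. Then $z_a=y_a+O(y^2)$, with coefficients affine in $t$. So $\cF=\Omega[[z]]$ and $v(z_a)\geq u$. The matrix $\partial z/\partial y$ is the identity modulo $y$ and has valuation $\geq0$, so its inverse also has valuation $\geq 0$.

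Write $D=d'+\Xi$, where $d'$ extends the differential of $\Omega$ by $d'z=0$, and $\Xi=\sum D(z_a)\partial_{z_a}$. Let $\hat\pi$ be the Taylor expansion of $\pi$. It is a bivector field in the variables $z$ which commutes with $D$. We have
\begin{equation}\label{equation-basic-bounds}
v(\partial_{z_a})\geq-u,\qquad v(Dz_a)\geq u,\qquad v(\hat\pi(dz_a,dz_b))\geq v(\pi).
\end{equation}

Let $\wt\beta\in\Omega$ be the image of $\beta$ under the Whitney map. This is the chain map that sends the indicator cochain of $(i_0,\dots,i_q)$ to $q!\sum_s(-1)^st_{i_s}dt_{i_0}\cdots\widehat{dt_{i_s}}\cdots dt_{i_q}$. Suppose that $\delta\beta^0=0$ on $\sigma$, which is automatic if $|\sigma|\leq3$. Then $\beta^0$ is a coboundary on the simplex, so its Whitney form has coefficients constant in $t$. Inspecting the other components gives
\begin{equation}\label{equation-beta-bounds}
v(\wt\beta)\geq v(\beta)-2u,\qquad v(d\wt\beta)\geq v(d\beta)-2u.
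\end{equation}

\subsection{Sums over trees}
In this subsection, all series are formal in $(\pi,\beta)$. The element $\Xi+\wt\beta+\hat\pi$ has curvature $d\wt\beta+\frac12[\hat\pi,\hat\pi]$ with respect to $d'$. We apply $\cU$ to it in the variables $z$. Let $\mu$ be the product of $\cF$. By Theorem \ref{theorem-weights}(3), the Hochschild cochain
\[
\mathbf b=\mu+\wt\beta+\sum_{q\geq1,\ s\leq2}\frac1{q!\,s!}\,\cU_{q+s}(\hat\pi^q,\Xi^s)
\]
of $\cF$ satisfies $[D,\mathbf b]+\frac12[\mathbf b,\mathbf b]=\mathbf c$, where
\[
\mathbf c=d\wt\beta+\sum_{q\geq0,\ s\leq3}\frac1{2\,q!\,s!}\,\cU_{q+s+1}([\hat\pi,\hat\pi],\hat\pi^q,\Xi^s).
\]
The bounds on $s$ hold because these terms have $2-s$ and $3-s$ arguments. Changing $i$ changes $z$ by a matrix over $R$, and changes $\Xi$ by a linear vector field. So $\mathbf b$ and $\mathbf c$ do not depend on $i$, again by Theorem \ref{theorem-weights}(3). They commute with restriction to faces.

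We transfer $\mathbf b$ to $R[1/p]$. Define $f*_{ijl}g$ as the usual signed sum over planar rooted trees with two leaves, formed as follows. The leaves carry $\iota f$ and $\iota g$. Each vertex has $0$, $1$ or $2$ inputs and carries a term of $\mathbf b$. The paths from the leaves to the root divide the plane into three regions, labeled $i,j,l$ from left to right. An internal edge carries $h_m$, where $m$ is the region on its left, and the root carries $\rho_i$.

We call a vertex \textbf{small} if it does not carry $\mu$. There are finitely many trees of each degree in $(\pi,\beta)$, and each gives a bidifferential operator. The only tree without a small vertex gives $fg$. Let $b_{ijl}$ be the sum of the others. By Lemma \ref{lemma-homotopy}, it can be computed on the face $\{i,j,l\}$.

\begin{lemma}\label{lemma-associator}
Up to sign, the associator of $*$ is the sum over trees with three leaves in which one vertex carries a term of $\mathbf c$ and the others carry terms of $\mathbf b$.
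\end{lemma}
\begin{proof}
Take the sum over $\mathbf b$-trees with three leaves and apply $[D,-]$ by the Leibniz rule. The result is zero, since $D\iota=0$ and $\rho_iD=0$. Each vertex contributes $[D,\mathbf b]$, and each internal edge contributes $1-\iota\rho_m$. The terms with $1$ merge two vertices, and they combine with $[D,\mathbf b]$ to give $\mathbf c$. The terms with $\iota\rho_m$ cut the tree in two. As $R[1/p]$ lies in degree $0$, such a term vanishes unless both pieces have two leaves. These terms form the associator.
\end{proof}

\begin{lemma}\label{lemma-linear}
Let $\eta$ be a cochain of degree $2$ or $3$. Consider the trees whose only small vertex carries the Whitney form $\wt\eta$. They all vanish if $\eta^0=0$. In degree $2$, their sum is $\pm\eta^0_{ijl}fg$.
\end{lemma}
\begin{proof}
No operator in these trees decreases $|\alpha|+|J|$, and $\rho_i$ kills the terms where it is positive. So we may set $y=dx=0$, and only $\eta^0$ contributes. In degree $2$, the identities $h_m^2=0$ and $\rho_ih_i=0$ leave the single term $\pm fg\,\rho_ih_jh_l\wt\eta$. Now $\rho_ih_j$ integrates $1$-forms along the edge from $j$ to $i$, and the $1$-form $h_l\wt\eta$ vanishes on the edges containing $l$. By Stokes' theorem, $\rho_ih_jh_l\wt\eta=\pm\int_{[i,j,l]}\wt\eta=\pm\eta^0_{ijl}$.
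\end{proof}

\subsection{Estimates}
In case (A), put $\nu=1/e$, so that $\nu\geq6u$. For $q\geq1$, let
\[
\theta_q=q\nu-2qu-\ell(2q+1)-v(q!).
\]

\begin{lemma}\label{lemma-numerics}
We have $\theta_1=\nu-2u$, and $\theta_q>\nu-u$ for $q\geq2$. Moreover, $\theta_q\geq\max(4u,\frac23qu)$ for all $q$.
\end{lemma}
\begin{proof}
We have $\theta_q-\nu\geq(4q-6)u-\ell(2q+1)-v(q!)$. Since $\ell(5)=0$, the first two claims hold for $q\leq2$. For $3\leq q\leq6$ we have $v(q!)=0$, and $\ell(2q+1)=\lfloor(2q+1)u\rfloor\leq2qu$ because $p-1$ is even. So $\theta_q\geq\nu$ in this range. For all $N\geq1$ we have $\ell(N)\leq(\frac76N-1)u$, which gives
\[
\theta_q-\nu\geq\bigl(\tfrac23q-\tfrac{31}6\bigr)u.
\]
This exceeds $-u$ for $q\geq7$. The last claim follows from these bounds and $\nu\geq6u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition-quantization}]
Let $K_n$ be the kernel of $\Lambda\to A_n$, so that $\fn K_n\subset K_{n+1}$. Call an operator on $R$ \textbf{negligible} if its values lie in $K_{n+1}R$.

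We first reduce (4) to a special case, using (2). On the simplex $\sigma$ we can write $\beta^0=\delta a+\eta^0$, where $\eta^0$ reduces to zero. By (2), the term $\eta^0$ contributes $\pm(\delta\eta^0)fgh=\pm(\delta\beta^0)fgh$ to the associator. So for (4) we may assume that $\beta^0=\delta a$, also over $R$. Thus \eqref{equation-beta-bounds} is available throughout.

\emph{Case \textup{(A)}.} An operator is negligible if its valuation exceeds $n\nu$. A vertex with $q$ copies of $\hat\pi$ and $s\leq2$ copies of $\Xi$ involves graphs with $2q+s$ edges. By Theorem \ref{theorem-weights}(1) and \eqref{equation-basic-bounds}, its valuation is at least
\[
q\nu+su-(2q+s)u-\ell(2q+1)-v(q!)=\theta_q.
\]
The vertex $\wt\beta$ has valuation $\geq\theta_1$. By Lemma \ref{lemma-numerics}, every small vertex has valuation $\geq4u$, and the series $b_{ijl}$ converges with values in $\fn R$. Changing $\pi$ or $\beta$ by a multiple of $K_{n+1}$ changes $b_{ijl}$ by a negligible operator.

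For (2), we have $v(\wt\eta)\geq n\nu-2u$. So a tree that contains $\wt\eta$ and another small vertex is negligible, and Lemma \ref{lemma-linear} gives the result. For the same reasons, the trees containing $d\wt\beta$ contribute nothing in (3) and (4).

For (4), we have $v([\pi,\pi])\geq(n+1)\nu$. A term of $\mathbf c$ with $[\hat\pi,\hat\pi]$ and $q$ further copies of $\hat\pi$ involves graphs with at most $2q+6$ edges. Its valuation is at least
\[
(n+1+q)\nu-(2q+3)u-\ell(2q+5)-v(q!)\geq(n-1)\nu+\theta_{q+2}+u>n\nu.
\]
So the associator is negligible by Lemma \ref{lemma-associator}.

For (1) and (3), we take $\sigma=\{i\}$. Then $z=y$ and $\Xi$ is constant, so only the terms with $s=0$ occur. There are no variables $t$, and we may drop the summand $u(|\alpha|+|J|)$ from the definition of $v$. The operators $\partial_y,h_i,\iota,\rho_i$ then all have valuation $\geq0$, and small vertices have positive valuation. Both $\epsilon$ and $[\pi,\pi]$ have valuation $\geq n\nu$. A vertex that contains one of them and $q\geq1$ further bivector fields has at most $2q+3$ edges. Its valuation is therefore at least
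\[
(n-1)\nu+\theta_{q+1}+2(q+1)u>n\nu.
\]
So only the trees whose sole small vertex is $\cU_1(\hat\epsilon)$, respectively $\frac12\cU_1([\hat\pi,\hat\pi])$, can contribute. Since $h_i$ vanishes in degree $0$, such a tree has just one vertex. This gives (1) and (3).

\emph{Case \textup{(B)}.} We keep only the trees of degree less than $r$ in $(\pi,\beta)$, where $[\pi,\pi]$ has degree $2$. Their graphs have at most $2r\leq p-1$ edges, so all weights are integral and all factorials are units. Regard such a tree as a multilinear function of $\pi$, $\beta$, $[\pi,\pi]$, $d\beta$ and its leaves. By \eqref{equation-basic-bounds} and \eqref{equation-beta-bounds}, it has valuation at least $-2(r-1)u>-1$. It is therefore integral, and its values are divisible by the product of any ideals of $\Lambda$ that divide its inputs.

Lemma \ref{lemma-associator} holds degree by degree, so it holds for the truncated product modulo $\fn^r\subset K_{n+1}$. A tree is negligible if one input is divisible by $K_{n+1}$, or if one is divisible by $K_n$ and another by $\fn$. The trees that remain are the same as in case (A), which gives (1)--(4).

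\emph{Independence of choices.} In both cases $b_{ijl}$ takes values in $\fn R$, so it induces an operator $\cO_{Y_n}\times\cO_{Y_n}\to\fm_{n+1}\otimes\cO_{Y_n}$. We saw that the lifts of $\pi$ and $\beta$ do not matter, and $R$ is unique up to isomorphism. Two lifts of the charts differ by $\sum\kappa_mg_m$ with $\kappa_m\in K_n$. Our estimates also hold for the charts $x+\sum\tau_mg_m$ over $\Lambda[[\tau]]$, so the resulting operator has values in $\fn R[[\tau]]$. Its specializations at $\tau=0$ and $\tau=\kappa$ agree modulo $\fn K_n$. Hence the local operators glue. They commute with reduction by construction.
\end{proof}

\part{Liftability}

\section{Noncommutative lifts}

\subsection{Noncommutative lifts from Fourier--Mukai functors}

\begin{definition}
A \textbf{noncommutative lift} $\cA$ of $Y$ to $A$ consists of sheaves of flat $A$-modules $\cA_{ij}$ on $U_{ij}$, associative $A$-bilinear compositions $\cA_{ij}\times\cA_{jl}\to\cA_{il}$ on $U_{ijl}$, and isomorphisms $\cA_{ij}\otimes_Ak\simeq\cO_{U_{ij}}$ under which the compositions become multiplication.
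\end{definition}

\begin{remark}\label{remark-ore}
Units exist automatically, and every section of $\cA_{ij}$ that lifts $1$ is invertible. Let $U$ be affine and $f\in\cA_{ii}(U)$. Then $[f,-]$ is nilpotent, so the powers of $f$ form an Ore set. The sections of $\cA_{ii}$ and $\cA_{ij}$ on $U_f$ are obtained by inverting $f$. Hence an isomorphism of algebras or bimodules of sections over $U$ that lifts the identity extends to an isomorphism of sheaves.
\end{remark}

\begin{proposition}\label{proposition-algebroid}
Let $\Phi:\Dqc(Y)\to\Dqc(X)$ be a fully faithful Fourier--Mukai functor. If $X$ lifts to $A$, then $Y$ has a noncommutative lift to $A$.
\end{proposition}
\begin{proof}
For an affine open $j:U\to Y$, put $E_U=\Phi(j_*\cO_U)$. This is a bounded complex, and $\RHom(E_U,E_{U'})=\cO(U')$ for affine $U'\subset U$.

The obstruction to lifting a bounded above complex $K$ across a square-zero ideal $I$ lies in $\Ext^2(K,K\otimes^{\mathrm L}I)$ \cite[Deformation Theory, Deformations of complexes on ringed topoi]{Stacks}. For a lift of $E_U$ and the extension $A_{n+1}\to A_n$, this group is $I_n\otimes\Ext^2(E_U,E_U)=0$. So each $E_U$ lifts to the given lift of $X$.

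Let $P$ and $P'$ lift $E_U$ and $E_{U'}$, where $U'\subset U$. By d\'evissage, $\RHom(P,P'\otimes^{\mathrm L}_AM)$ lies in degree $0$ for every finite $A$-module $M$, so it is an exact functor of $M$. Hence $\Hom(P,P')$ is flat over $A$, with reduction $\cO(U')$.

Choose a lift $P_i$ of $E_{U_i}$. For each affine $U\subset U_i$, choose a lift $P_{i,U}$ of $E_U$ and a map $P_i\to P_{i,U}$ that reduces to $1$. Composition with a map that reduces to $1$ is a bijection on the Hom modules above. So there are unique compatible maps $P_{i,U}\to P_{i,U'}$, and
\[
\cA_{ij}(U)=\Hom(P_{j,U},P_{i,U})
\]
is a presheaf on the affine opens of $U_{ij}$, compatibly with composition. It is an iterated extension of copies of $\cO$, so it is a sheaf.
\end{proof}

\subsection{Dequantization in one step}
Call a datum $(\pi,\beta)$ on $Y_n$ \textbf{almost closed} if $[\pi,\pi]=0$, $\delta\beta^0=0$, and $d\beta$ reduces to zero. Call it \textbf{closed} if moreover $d\beta=0$. Given an almost closed datum and a lift $Y_{n+1}$ of $Y_n$, Proposition \ref{proposition-quantization}(4) shows that the products $*_{ijl}$ on $\cO_{Y_{n+1}}$ form a noncommutative lift $Q(Y_{n+1},\pi,\beta)$ to $A_{n+1}$. We put $Q(Y_1,0,0)=\cO_Y$.

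\begin{proposition}\label{proposition-step}
Let $\cA$ be a noncommutative lift to $A_{n+1}$. Suppose that $\cA\otimes A_n\simeq Q(Y_n,\bar\pi,\bar\beta)$ for a closed datum $(\bar\pi,\bar\beta)$. Then $Y_n$ has a lift $Y_{n+1}$ to $A_{n+1}$, and $\cA\simeq Q(Y_{n+1},\pi,\beta)$ for an almost closed datum $(\pi,\beta)$ that reduces to $(\bar\pi,\bar\beta)$.
\end{proposition}
\begin{proof}
All isomorphisms below are required to lift the given one over $A_n$. The numbers (1)--(4) refer to Proposition \ref{proposition-quantization}. Choose any $\beta$ that reduces to $\bar\beta$. Note that $\delta\beta^0$ vanishes on quadruples with a repeated index.

\emph{Step 1: the algebras.} On $U_i$, choose a lift $\cO_i'$ of $\cO_{Y_n}$ and a bivector field $\pi_i$ that reduces to $\bar\pi$. The product $*_{iii}$ on $\cO_i'(U_i)$ and the associative product of $\cA_{ii}(U_i)$ lift the same product on a free module. So the associator of $*_{iii}$ is a Hochschild coboundary of $\cO_Y(U_i)$ with coefficients in $I_n$. The antisymmetrization of a coboundary is zero, so (3) gives $[\pi_i,\pi_i]=0$. Thus $*_{iii}$ is associative.

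The two products now differ by a class in $I_n\otimes\mathrm{HH}^2(\cO_Y(U_i))=I_n\otimes\Gamma(U_i,\bigwedge^2\rT_Y)$. By (1), we can change $\pi_i$ to make this class zero. Then $(\cO_i',*_{iii})\simeq\cA_{ii}$, and we fix such an isomorphism.

\emph{Step 2: the Poisson structure.} On $U_{ij}$, form the products for the two indices $i,j$ using $\pi_i$. They are associative by (4). Choose a section of $\cA_{ij}\otimes A_n$ that lifts $1$, and lift it both for these products and in $\cA$. Conjugation by the two lifts gives isomorphisms
\[
(\cO_i',*^{\pi_i}_{jjj})\simeq(\cO_i',*^{\pi_i}_{iii})\simeq\cA_{ii}\simeq\cA_{jj}\simeq(\cO_j',*^{\pi_j}_{jjj}),
\]
whose composite is the identity over $A_n$. By (1), $\cU_1(\pi_i-\pi_j)$ is a Hochschild coboundary, so $\pi_i=\pi_j$. We obtain a global $\pi$.

\emph{Step 3: the scheme.} Let $U\subset U_{ij}$ be affine, and let $g:\cO_j'|_U\to\cO_i'|_U$ be an isomorphism of commutative lifts. Through $g$, the products $*_{iij}$ and $*_{ijj}$ make $\cO_i'(U)$ an $(\cA_{ii}(U),\cA_{jj}(U))$-bimodule $L(g)$.

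The isomorphism classes of flat bimodules that lift $\cA_{ij}(U)\otimes A_n$ form a torsor under $I_n\otimes\mathrm{HH}^1(\cO_Y(U))=I_n\otimes\rT_Y(U)$. Changing $g$ by a derivation translates the class of $L(g)$ by that derivation. So there is a unique $g_{ij}$ with $L(g_{ij})\simeq\cA_{ij}(U)$.

On $U_{ijl}$, the product $*_{ijl}$ gives $L(g_{ij})\otimes_{\cA_{jj}}L(g_{jl})\simeq L(g_{ij}g_{jl})$, by (4) for three indices. We also have $\cA_{ij}\otimes_{\cA_{jj}}\cA_{jl}\simeq\cA_{il}$. Uniqueness gives $g_{ij}g_{jl}=g_{il}$. So the $\cO_i'$ glue to a lift $Y_{n+1}$.

\emph{Step 4: the compositions.} Choose bimodule isomorphisms $L(g_{ij})\simeq\cA_{ij}$. The composition of $\cA$ and the product $*_{ijl}$ are then two bimodule isomorphisms $L(g_{ij})\otimes L(g_{jl})\to L(g_{il})$ that agree over $A_n$. They differ by a factor $1+c_{ijl}$ with $c_{ijl}\in I_n\otimes\cO_Y(U_{ijl})$. Since $\cA$ is associative, (4) gives $\delta c=\pm\delta\beta^0$, which is alternating.

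The inclusion of alternating cochains into all cochains is a quasi-isomorphism. So $c$ is the sum of an alternating cochain and a coboundary. We remove the coboundary by rescaling the bimodule isomorphisms. Now replace $\beta$ by $\beta\pm c$. By (2), the products agree with those of $\cA$, and then (4) gives $\delta\beta^0=0$.
\end{proof}

\section{Derived invariance of liftability}

\subsection{Closing the cochain}
To iterate Proposition \ref{proposition-step}, we must replace an almost closed datum by a closed one. In both cases (A) and (B), $\fm$ has divided powers compatible with those of $pW$. In case (B) we take them to vanish in degrees $\geq p$. Let $\mathsf C=\mathrm R\Gamma_{\cris}(Y/W)$. The comparison and base change theorems \cite[\S7]{BO} give
\[
\fm_{n+1}\otimes_{A_n}\check C^\bullet(Y_n)\simeq\fm_{n+1}\otimes^{\mathrm L}_W\mathsf C
\]
for every lift $Y_n$, compatibly with reduction.

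\begin{lemma}\label{lemma-closing}
Let $L\geq1$, and let $T\subset\rH^2_{\dR}(Y)$ be a subspace that surjects onto $\rH^2(Y,\cO_Y)$. Put $S_0=0$. Suppose that for $1\leq n\leq L$ there are subgroups $S_n\subset\rH^2(\fm_{n+1}\otimes^{\mathrm L}\mathsf C)$ such that:
\begin{enumerate}
\item[(a)] $S_n$ contains the image of $I_n\otimes T$;
\item[(b)] a class in $S_{n-1}$ lifts to $S_n$ whenever its Bockstein in $I_n\otimes\rH^3_{\dR}(Y)$ maps to zero in $I_n\otimes\rH^3(Y,\cO_Y)$.
\end{enumerate}
If $Y$ has a noncommutative lift $\cA$ to $A_{L+2}$, then $Y$ lifts to $A_{L+2}$.
\end{lemma}
\begin{proof}
We may assume $I_{L+1}\neq0$. We show by induction on $n\leq L$ that $\cA\otimes A_{n+1}\simeq Q(Y_{n+1},\pi,\beta)$ for a closed datum with $[\beta]\in S_n$. This is trivial for $n=0$.

Given the statement for $n-1$, Proposition \ref{proposition-step} provides $Y_{n+1}$ and an almost closed datum $(\pi,\beta)$. The cocycle $d\beta$ represents the Bockstein of $[\bar\beta]$, and $\delta\beta^0=0$. By (b), there is a cocycle $\beta'$ that reduces to $\bar\beta$ and has $[\beta']\in S_n$. Now $(\beta-\beta')^0$ is a \v Cech cocycle with coefficients in $I_n$. So it equals $\eta^0$ for a cocycle $\eta$ whose class lies in $I_n\otimes T$. By Proposition \ref{proposition-quantization}(2), replacing $\beta$ by $\beta'+\eta$ does not change the products. The new cochain is closed, and its class lies in $S_n$ by (a).

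One more application of Proposition \ref{proposition-step} gives $Y_{L+2}$.
\end{proof}

\subsection{Degeneration over truncated Witt vectors}
The next lemma is due to Deligne and Illusie \cite{DI} for $a=1$, and to Fontaine--Messing \cite{FM} and Kato \cite{Kato} for lifts to $W$. We run the argument of the latter two papers with a truncated lift.

\begin{lemma}\label{lemma-degeneration}
Let $Y'$ be a lift of $Y$ to $W_{a+1}$, and let $Y'_a$ be its reduction to $W_a$. Then $\rH^2_{\dR}(Y'_a/W_a)\to\rH^2(Y'_a,\cO)$ is surjective.
\end{lemma}
\begin{proof}
Choose smooth formal $W$-schemes $P_i$ that lift $Y'|_{U_i}$, with lifts $\varphi$ of Frobenius. For a set of indices $\sigma$, let $P_\sigma=\prod_{i\in\sigma}P_i$. Let $\mathcal D$ be the $p$-completed divided power envelope of $U_\sigma$ in $P_\sigma$, which is $p$-torsion free.

Locally, choose a smooth formal subscheme of $P_\sigma$ that lifts $Y'|_{U_\sigma}$, cut out by a regular sequence $f$. Let $\mathcal J\subset\mathcal D$ be its divided power ideal. The complexes $\mathcal J^{[s-\bullet]}\otimes\Omega^\bullet_{P_\sigma}$ form a filtration with torsion free graded pieces. For $s\leq3$, Frobenius is divisible by $p^s$ on the $s$-th step. On its generators, $\varphi_s=\varphi/p^s$ is given by
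\[
\varphi_s(f^{[\alpha]}\omega)=\frac{p^{|\alpha|+q-s}}{\alpha!}\Bigl(\frac{\varphi(f)}p\Bigr)^\alpha\frac{\varphi(\omega)}{p^q},\qquad\omega\in\mathcal D\otimes\Omega^q,\quad|\alpha|+q\geq s.
\]
Another choice of subscheme changes $f$ by a multiple of $p^{a+1}$. So modulo $p^a$, the filtration and the maps $\varphi_s$ depend only on $Y'$, and they are functorial in $\sigma$. Passing to \v Cech complexes, we obtain complexes $F^0\supset\dots\supset F^3$ of $W_a$-flat sheaves with $F^s\simeq\Omega^{\geq s}_{Y'_a}$. They come with semilinear maps $\varphi_s:F^s\to F^0$ such that $\varphi_{s-1}|_{F^s}=p\varphi_s$.

Let $\psi:\bigoplus_{s=1}^3F^s\to\bigoplus_{s=0}^3F^s$ send $x\in F^s$ to $(x,-px)\in F^{s-1}\oplus F^s$. This map is injective, with flat cokernel $\overline F$, and the $\varphi_s$ define a map $\overline F\to F^0$. Modulo $p$ we have
\[
\overline F/p\simeq\cO_Y\oplus\Omega^1_Y[-1]\oplus\Omega^2_Y[-2]\oplus\Omega_Y^{\geq3}.
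\]
On cohomology sheaves of degree $\leq3$, the map to $F^0/p$ is the inverse Cartier operator, as one sees on a single $P_i$. It is therefore bijective in degrees $\leq2$ and injective in degree $3$. By d\'evissage, the cone of $\overline F\to F^0$ lies in degrees $\geq3$. So $\rH^2(\overline F)$ and $\rH^2(F^0)$ have the same length.

On the other hand, $\rH^2(\overline F)$ is an extension of $\ker\rH^3(\psi)$ by $\operatorname{coker}\rH^2(\psi)$. This cokernel has length at least that of $\rH^2(F^0)$. Hence $\rH^3(\psi)$ is injective. An element of $\ker(\rH^3(F^1)\to\rH^3(F^0))$ that is killed by $p$ lies in $\ker\rH^3(\psi)$. So $\rH^3(F^1)\to\rH^3(F^0)$ is injective, which proves the lemma.
\end{proof}

\begin{lemma}\label{lemma-witt-subgroups}
Let $A=W_{L+2}$ with $L\geq1$. If $Y$ has a lift $Y'$ to $W_{L+1}$, then there are $T,S_1,\dots,S_L$ as in Lemma \ref{lemma-closing}.
\end{lemma}
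\begin{proof}
Multiplication by $p$ identifies $W_n$ with $\fm_{n+1}$. So $\rH^2(\fm_{n+1}\otimes^{\mathrm L}\mathsf C)$ becomes $H_n:=\rH^2_{\dR}(Y'_n/W_n)$.

Let $G_a\subset\rH^2(Y,\cO_Y)$ be the image of $\rH^2(Y'_a,\cO)$. Choose a basis $(g_s)$ of $G_1$ adapted to the flag $G_L\subset\dots\subset G_1$. Let $a_s\leq L$ be the largest $a$ with $g_s\in G_a$. By Lemma \ref{lemma-degeneration}, $g_s$ lifts to some $\beta_s\in H_{a_s}$. For $n\leq a_s$, let $\beta_{s,n}\in H_n$ be the reduction of $\beta_s$. For $n>a_s$, let it be the image of $\beta_s$ under $p^{n-a_s}:W_{a_s}\to W_n$. Let $S_n$ be the $W$-span of the $\beta_{s,n}$, and let $T=S_1$. Condition (a) is clear.

Consider (b) for $2\leq n\leq L$. The Bockstein of $\beta_{s,n-1}$ is zero if $a_s\geq n$, and it equals the Bockstein of $\beta_s$ if $a_s<n$. We claim that the latter classes have linearly independent images in $\rH^3(Y,\cO_Y)$. Suppose there is a nontrivial relation with coefficients $\bar c_s$, and let $a$ be the largest $a_s$ that occurs in it. Lift the nonzero coefficients to $c_s\in W$. Then the image of $\sum c_s\beta_{s,a}$ in $\rH^2(Y'_a,\cO)$ lifts to $Y'_{a+1}$. So $\sum_{a_s=a}\bar c_sg_s\in G_{a+1}$, which contradicts the choice of basis.

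Thus, if $\sum c_s\beta_{s,n-1}$ satisfies the hypothesis of (b), then $p$ divides $c_s$ whenever $a_s<n$. For such $s$, the class $\beta_{s,n}$ reduces to $p\beta_{s,n-1}$. For the other $s$, it reduces to $\beta_{s,n-1}$. So the class lifts to $S_n$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{theorem-nc-to-commutative}
Let $p\geq7$, and suppose that $Y$ and $A$ satisfy one of the conditions \textup{(1)--(3)} of Theorem \ref{intro-main}. If $Y$ has a noncommutative lift to $A$, then $Y$ lifts to $A$.
\end{theorem}
\begin{proof}
In each case $A$ is of kind (A) or (B), and Proposition \ref{proposition-step} with $n=1$ gives a lift to $A_2$.

(1) We use induction. If $Y$ lifts to $W_{L+1}$ and has a noncommutative lift to $W_{L+2}$, then it lifts to $W_{L+2}$ by Lemmas \ref{lemma-witt-subgroups} and \ref{lemma-closing}.

(2) Since $p\notin\fm^2$, the ring $W_2$ is a quotient of $A_2$, so $Y$ lifts to $W_2$. By Lemma \ref{lemma-degeneration}, we can apply Lemma \ref{lemma-closing} with $L=1$, $T=\rH^2_{\dR}(Y)$ and $S_1=I_1\otimes T$.

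(3) Let $T$ be the image of $\rH^2_{\cris}(Y/W)$, and let $S_n$ be the image of $\fm_{n+1}\otimes\rH^2_{\cris}(Y/W)$. The maps $S_n\to S_{n-1}$ are surjective, so Lemma \ref{lemma-closing} applies for every $L$.
\end{proof}

\begin{theorem}\label{theorem-main}
Let $p\geq7$, and suppose that $Y$ and $A$ satisfy one of the conditions \textup{(1)--(3)} of Theorem \ref{intro-main}. Let $X$ be a smooth proper variety with a fully faithful Fourier--Mukai functor $\Dqc(Y)\to\Dqc(X)$. If $X$ lifts to $A$, then so does $Y$.
\end{theorem}
\begin{proof}
Combine Proposition \ref{proposition-algebroid} and Theorem \ref{theorem-nc-to-commutative}.
\end{proof}

\section{Failure of derived invariance over ramified rings}

In this section $p$ is any prime, and $A$ is any artin local ring with residue field $k$ such that $0\neq p\in\fm^2$. As in Serre's examples \cite{Serre}, we pass from group actions to varieties by taking free quotients. The obstruction comes from the action of a ramified ring of integers on a Lie algebra, as in the theory of local models \cite{PR}.

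Choose $r$ such that $d=p^{r-1}(p-1)$ satisfies $\fm^d=0$. Let $\zeta$ be a primitive $p^r$-th root of unity, and put $G=\langle\zeta\rangle$, $O=\bZ[\zeta]$ and $\tau=\zeta-1$. The minimal polynomial of $\tau$ can be written in two ways:
\[
E(\tau)=\tau h(\tau)+p=\tau^d+p\,g(\tau),
\]
where $h\equiv\tau^{d-1}\pmod p$ and $g(0)=1$. Let $J_i=k[\tau]/(\tau^i)$, so that $O\otimes k=J_d$.

\subsection{Abelian varieties with cyclotomic multiplication}

\begin{lemma}\label{lemma-abelian}
There is an abelian variety $C$ over $k$ with an action of $O$ such that $\Lie C\simeq J_1^a\oplus J_d^b$ and $\Lie C^\vee\simeq J_{d-1}^a$ for some $a>0$ and $b\geq0$. Here $\zeta$ acts on the dual $C^\vee$ by $(\zeta^\vee)^{-1}$.
\end{lemma}
\begin{proof}
We first work over $\overline\bF_p$. Let $M$ be the free $O\otimes W(\overline\bF_p)$-module with basis $(e_i)_{i\in\bZ/(2d-2)}$. Define an $O$-linear Frobenius by $Fe_i=\tau^{j_i}e_{i+1}$, where $d$ of the $j_i$ equal $1$ and the other $d-2$ equal $d$. Then $pM\subset FM$. Since $\sum j_i=d(d-1)$, the Dieudonn\'e module $M$ is isoclinic of slope $1/2$.

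Let $C_0$ be the tensor product of a supersingular elliptic curve with $O^{d-1}$. The Dieudonn\'e--Manin classification with coefficients in $\bQ_p(\zeta)$ gives an $O$-linear isomorphism $M[1/p]\simeq\rH^1_{\cris}(C_0)[1/p]$. So $M=\rH^1_{\cris}(C)$ for some $C$ that is $O$-linearly isogenous to $C_0$. The Jordan type of $\tau$ on $\Lie C$ is that of $M/FM$, namely $(j_i)$. On $\Lie C^\vee=\rH^1(C,\cO_C)$ it is that of $FM/pM$, namely $(d-j_i)$.

Finally, descend $C$ and its action to a finite field, take the Weil restriction to $\bF_p$, and extend scalars to $k$. This multiplies all the multiplicities by the same integer.
\end{proof}

\begin{lemma}\label{lemma-modules}
\leavevmode
\begin{enumerate}
\item There is an $s\geq1$ such that $J_1^a\oplus J_{d-1}^a\oplus J_d^b$ lifts to an $A$-flat $O\otimes A$-module whenever $s$ divides $a$.
\item If $a>0$, then $J_1^a\oplus J_d^b$ has no such lift.
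\end{enumerate}
\end{lemma}
\begin{proof}
Recall that a map of flat $A$-modules which is injective modulo $\fm$ is injective and has flat cokernel.

(1) Write $p=\sum x_iy_i$ with $x_i,y_i\in\fm$. If two square matrices satisfy $PQ=QP=c$, then the matrices
\[
\begin{pmatrix}P&x\\-y&Q\end{pmatrix},\qquad\begin{pmatrix}Q&-x\\y&P\end{pmatrix}
\]
have product $c+xy$ in either order. By induction, there are $s\times s$ matrices $P,Q$ with entries in $\fm$ and $PQ=QP=p$. Over $A[\tau]$ we then have
\[
\begin{pmatrix}\tau&-P\\Q&h\end{pmatrix}\begin{pmatrix}h&P\\-Q&\tau\end{pmatrix}=E(\tau).
\]
The cokernel of the first matrix is flat over $A$, is killed by $E(\tau)$, and reduces to $J_1^s\oplus J_{d-1}^s$. The module $J_d$ lifts to $O\otimes A$.

(2) Suppose there is a lift. Lift a basis of $J_d^b$ and divide by the free submodule that it generates. We obtain a free $A$-module of rank $a$ on which $\tau$ acts by a matrix $N$ with entries in $\fm$. Then $p\,g(N)=-N^d=0$. Since $g(N)$ is invertible, $p=0$ in $A$, which is a contradiction.
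\end{proof}

\begin{lemma}\label{lemma-lie}
An abelian variety $B$ over $k$ with an action of $O$ lifts to $A$, together with the action, if and only if $\Lie B$ lifts to an $A$-flat $O\otimes A$-module.
\end{lemma}
\begin{proof}
Necessity is clear. Let $L$ lift $\Lie B$, and suppose that $B_n$ is a lift to $A_n$ with $\Lie B_n\simeq L\otimes A_n$. Give $I_n$ the trivial divided powers, and let $\mathbf D$ be the value of the covariant Dieudonn\'e crystal of $B_n$ on $A_{n+1}$.

The Dieudonn\'e module of $B$ is torsion free over the discrete valuation ring $O\otimes W$, so it is free. Since $\mathbf D$ is flat over $A_{n+1}$, it follows that $\mathbf D$ is free over $O\otimes A_{n+1}$. Hence the surjection $\mathbf D\otimes A_n\to\Lie B_n$ lifts to an $O$-linear surjection $\mathbf D\to L\otimes A_{n+1}$. Its kernel is an $O$-stable lift of the Hodge filtration. By the Grothendieck--Messing theorem \cite[Chapter V]{Messing}, it defines a lift $B_{n+1}$ with an action of $O$ and with Lie algebra $L\otimes A_{n+1}$.
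\end{proof}

\subsection{The examples and the classification}

\begin{theorem}\label{theorem-ramified}
Assume $0\neq p\in\fm^2$. There are dual abelian schemes $X,Y$ over a smooth projective $k$-variety such that the variety $X$ lifts to $A$ and the variety $Y$ does not. The varieties $X$ and $Y$ are smooth, projective and derived equivalent.
\end{theorem}
\begin{proof}
Take $C$ from Lemma \ref{lemma-abelian}, and replace it by $C^s$ with $s$ as in Lemma \ref{lemma-modules}. The Godeaux--Serre construction \cite[Corollary 3.7]{Kothari} gives a smooth complete intersection of relative dimension $3$ over $W$ with a free action of $G$. Let $Z$ be its special fiber, and put
\[
X=(C^\vee\times C\times Z)/G,\qquad Y=(C\times C\times Z)/G.
\]
These are smooth and projective, and they are dual abelian schemes over $(C\times Z)/G$. The relative Poincar\'e bundle gives a derived equivalence between them \cite[Theorem 1.1]{Mukai}.

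By Lemmas \ref{lemma-modules}(1) and \ref{lemma-lie}, $C^\vee\times C$ lifts to $A$ with its action of $G$. So $X$ lifts to $A$.

Suppose that $Y$ lifts to $A$. Then its \'etale cover $C^2\times Z$ has a $G$-equivariant lift $\mathcal T$. Let $\mathrm{pr}:C^2\times Z\to C^2$ be the projection. Since $\rH^0(Z,\cO_Z)=k$ and $\rH^1(Z,\cO_Z)=0$, the sheaf $\mathrm{pr}_*\cO_{\mathcal T}$ defines a flat $G$-equivariant lift $\mathcal B$ of the scheme $C^2$. After we lift the origin, $\mathcal B$ is an abelian scheme \cite[Proposition 6.15]{GIT}. The element $\zeta$ acts on it as a translation composed with a homomorphism, and this homomorphism lifts $\zeta$. Reduction is injective on endomorphisms, so the action of $O$ lifts to $\mathcal B$. Then $\Lie\mathcal B$ contradicts Lemma \ref{lemma-modules}(2).
\end{proof}

\begin{corollary}\label{corollary-classification}
Let $p\geq7$, and let $(A,\fm)$ be an artin local ring with residue field $k$. Assume that $A=R/\fm_R^n$ for a regular local ring $R$, or that $\fm^3=0$. Then liftability to $A$ is a derived invariant if and only if $pA=0$ or $p\notin\fm^2$.
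\end{corollary}
\begin{proof}
If $pA=0$, then $A$ is a $k$-algebra and every variety lifts. If $0\neq p\in\fm^2$, apply Theorem \ref{theorem-ramified}. Suppose that $p\notin\fm^2$. If $\fm^3=0$, apply case (2) of Theorem \ref{theorem-main}. If $A=R/\fm_R^n$, then the completion of $R$ is a power series ring over $W$ by Cohen's structure theorem. So there are local homomorphisms $W_n\to A\to W_n$ that induce the identity on $k$. Hence a variety lifts to $A$ exactly when it lifts to $W_n$, and case (1) of Theorem \ref{theorem-main} applies.
\end{proof}

\end{document}
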